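\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\BC}{\mathbb C}\newcommand{\BQ}{\mathbb Q}\newcommand{\BZ}{\mathbb Z}
\newcommand{\BF}{\mathbb F}\newcommand{\BP}{\mathbb P}\newcommand{\BG}{\mathbb G}
\newcommand{\CB}{\mathcal B}\newcommand{\CI}{\mathcal I}\newcommand{\CO}{\mathcal O}
\newcommand{\CP}{\mathcal P}\newcommand{\CV}{\mathcal V}\newcommand{\sfp}{\mathsf p}
\newcommand{\SL}{\mathrm{SL}}\newcommand{\GL}{\mathrm{GL}}\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\PGSO}{\mathrm{PGSO}}\newcommand{\HSpin}{\mathrm{HSpin}}
\newcommand{\Ind}{\mathrm{Ind}}\newcommand{\Hom}{\mathrm{Hom}}\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\rk}{\operatorname{rk}}\newcommand{\ord}{\operatorname{ord}}
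\newcommand{\vol}{\operatorname{vol}}\newcommand{\pair}[1]{\langle #1\rangle}

\begin{document}
\title[Multiplicity one and unramified periods]{Multiplicity one and the unramified computation of strongly tempered periods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that local multiplicity one forces the unramified factor of a strongly tempered period over a reductive subgroup to be a ratio of Langlands $L$-factors. The period may involve a theta series and an automorphic form of any Arthur type, so its Hamiltonian space need not be smooth or hyperspherical. The central $L$-factor is attached to an explicit symplectic representation. Under a condition on a Springer fiber we bound the degree of the $L$-function, which reduces the exact formula to a dimension count. As an application we evaluate three periods of minimal representations whose $L$-functions lie outside Knop's list.
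\end{abstract}
\maketitle

\section{Introduction}

\subsection{Periods and $L$-functions}
The duality of Ben-Zvi, Sakellaridis and Venkatesh \cite{BZSV} predicts that the square of a hyperspherical period is an $L$-value. Mao, Wan and Zhang \cite{MWZ} listed the strongly tempered cases, using Knop's classification \cite{K} of multiplicity free symplectic representations. One of their aims was to explain the Rankin--Selberg integrals, which have been found and evaluated one at a time (see \cite{Bu}). Their unramified identities are checked case by case. Moreover, many integrals lie outside their list, because a general degenerate Eisenstein series or a minimal representation corresponds to a singular Hamiltonian space.

Local uniqueness explains why a period is an Euler product. It does not explain why the Euler factors are $L$-factors, or which ones they are. In this paper we address these two questions for all strongly tempered periods over reductive subgroups, with no classification.

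\subsection{Strongly tempered data}
A \emph{datum} consists of
\begin{itemize}
\item split connected reductive groups $G_1,G_2,H$ and a homomorphism $H\to G=G_1\times G_2$ whose first component is a closed embedding;
\item a symplectic representation $S$ of $H$;
\item a homomorphism $e:\SL_2(\BC)\to\hat G_2$.
\end{itemize}
The period we have in mind is $\int_{[H]}\phi\cdot E\cdot\Theta_S$. Here $\phi$ is a cusp form on $G_1$, $E$ is an automorphic form on $G_2$ of Arthur type $e$, and $\Theta_S$ is a theta series. The reductive quadruples of \cite{MWZ} have $G_2=1$.

The groups and $S$ are defined over some $\BZ[1/2N]$, with compatible split maximal tori $T_H\to T=T_1\times T_2$. Let $h\in X_*(\hat T_2)$ be the cocharacter of $e$, taken dominant. Let $\hat Z$ be the centralizer of $e$, and $\hat A\subset\hat T_2$ a maximal torus of $\hat Z$.

Let $F$ be a nonarchimedean local field with residue cardinality $q$ prime to $2N$, and put $u=q^{-1/2}$. For unitary $x\in\hat T_1$ and $y\in\hat A$, let $\pi_x$ and $\Pi_y$ be the irreducible unramified representations of $G_1(F)$ and $G_2(F)$ with Satake parameters $x$ and $y\,h(u)$. Let $\omega$ be the Weil representation of $S$ for an unramified additive character $\psi$.

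We assume that $S$ is anomaly free in the following concrete sense, which is automatic if $S$ is zero or polarized. Let $\mathsf L\subset S$ be a Lagrangian stable under a Borel subgroup $B_H$. The sum of the weights of $\mathsf L$ is congruent to a character of $H$ modulo $2X^*(T_H)$. For the fields $F$ considered, the Schr\"odinger action of $B_H(F)$ on $\mathcal S((S/\mathsf L)(F))$ extends to an action of $H(F)$ that lifts the projective Weil representation.

Put $V=\pi_x\otimes\Pi_y\otimes\omega$. Let $v^\circ\in V$ and $\tilde v^\circ\in\tilde V$ be spherical vectors with $\pair{v^\circ,\tilde v^\circ}=1$. With $\vol H(\CO)=1$, define
$$\CI(v,\tilde v)=\int_{H(F)}\pair{gv,\tilde v}\,dg,\qquad I(x,y)=\CI(v^\circ,\tilde v^\circ).$$
So $I$ is the unramified local relative character, as in \cite{II,MWZ}.

For $\mu\in X_*(T_H)$ let $\mu^+$ be its $G$-dominant conjugate, and put
$$\kappa(\mu)=\pair{2\varrho-h,\mu^+}+\tfrac12\sum_{\beta}|\pair{\beta,\mu}|-\sum_{\alpha}|\pair{\alpha,\mu}|.$$
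Here $2\varrho$ is the sum of the positive roots of $G$, $\beta$ runs over the weights of $S$, and $\alpha$ runs over the roots of $H$.

\begin{defn}
The datum is \emph{strongly tempered} if $\kappa(\mu)>0$ for all $\mu\ne0$. Then $\CI$ converges absolutely. Such a datum is \emph{Eulerian} if there is a prime power $q_0$ such that, for $F=\BF_q((\varpi))$ with $q$ any power of $q_0$, the form $\CI$ has rank at most one for a dense set of unitary $(x,y)$.
\end{defn}

In particular the datum is Eulerian if $\dim\Hom_{H(F)}(V,\BC)\le1$ for generic $(x,y)$.

\subsection{Statement of main results}
Let $V_\mu$ be the irreducible representation of $\hat G$ with extremal weight $\mu$. Let $V_\mu^{\rm top}$ be the subspace on which $h$ has its largest weight. It is a representation of $\hat G_1\times\hat Z$. Call a weight of $\hat T_1\times\hat A$ \emph{moving} if it is nontrivial on $\hat T_1$.

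\begin{thm}\label{main1}
For every strongly tempered Eulerian datum there are finitely many virtual representations $\hat\rho_k$ $(k\ge1)$ of $\hat G_1\times\hat Z^\circ$, independent of $F$, such that
$$I(x,y)=\frac{\prod_k L(k/2,(x,y),\hat\rho_k)}{L(1,\pi_x,\Ad)}.$$
All moving weights of the $\hat\rho_k$ have nonnegative multiplicity. The representation $\hat\rho_1$ is a true representation, it is symplectic, and
\begin{equation}\label{rho1}
\hat\rho_1=\bigoplus_{\mu\ H\text{-dominant},\ \kappa(\mu)=1}V_\mu^{\rm top}.
\end{equation}
\end{thm}

Let $\Phi_1$ be the set of roots of $G_1$, $\CB$ the flag variety of $\hat G_2$, and $\CB_e$ the Springer fiber of $e$. Put $\Delta_{G_1}=q^{\dim G_1}/|G_1(\BF_q)|$.

\begin{thm}\label{main2}
Assume in addition that $H^*(\CB,\BQ)\to H^*(\CB_e,\BQ)^{\hat Z}$ is onto. Then the $\hat\rho_k$ together have at most
$$n_0=2\rk H+|\Phi_1|+2\dim\CB_e$$
moving weights, counted with multiplicity. If $\hat\rho_1$ already has $n_0$ moving weights, then
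\begin{equation}\label{exact}
I(x,y)=\frac{\Delta_{G_1}}{\mathcal Z(y)}\cdot\frac{L(1/2,(x,y),\hat\rho_1)}{L(1,\pi_x,\Ad)},\qquad
\mathcal Z(y)=\sum_{j\ge0}u^j\operatorname{tr}\big(y\mid(\mathrm{Sym}^j\hat\rho_1)^{\hat G_1}\big),
\end{equation}
and $\mathcal Z(y)$ is a finite product of abelian $L$-factors and their inverses.
\end{thm}

The condition on $\CB_e$ is empty when $G_2=1$. So for an Eulerian reductive quadruple, \eqref{rho1} gives the candidate for the dual representation, and a dimension count proves the unramified identity of \cite[Conjecture 1.1(1)]{MWZ}.

\begin{rmk}
Our results are local, and they concern strongly tempered periods with no Fourier coefficient. We expect that $\hat\rho_k$ never has moving weights for $k\ge2$. We prove this only in the situation of \eqref{exact}.
\end{rmk}

\subsection{Rankin--Selberg integrals and new periods}
The recipe is easy to apply. The exterior cube integral of Ginzburg and Rallis \cite{GR} has $G_1=\mathrm{PGL}_6$, $G_2=H=\mathrm{PGSp}_6$, $S=0$, and $e$ of type $[3,3,1]$. For dominant $\mu=(\mu_1,\mu_2,\mu_3)$ one finds $\kappa(\mu)=2\mu_1$. So $\hat\rho_1$ consists of two copies of $\wedge^3$, and its dimension is $40=6+30+4=n_0$.

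The next result is unconditional. It concerns the triple product of a cusp form, the minimal representation, and an Eisenstein series in three variables. We write $T(\tau)=\tau\oplus\tau^\vee$.

\begin{thm}\label{main3}
Let $n\in\{4,5,6\}$, $H=G_1=\PGSO_{2n}$, $G_2=H\times H$ and $S=0$. Let $e=(e_1,e_2)$ have Jordan types $[2n-3,3]$ and $[2^{2n-6},1^{12-2n}]$. This datum is strongly tempered and Eulerian, and \eqref{exact} holds with the following $\hat\rho_1$.
\begin{center}
\begin{tabular}{|c|c|c|}\hline
$n$&$\hat Z^\circ$, up to isogeny&$\hat\rho_1$\\\hline
$4$&$\SL_2^3$&$std_8\otimes std_{\SL_2,1}\oplus\HSpin_8^+\otimes std_{\SL_2,2}\oplus\HSpin_8^-\otimes std_{\SL_2,3}$\\\hline
$5$&$\Sp_4\times\GL_1$&$std_{10}\otimes std_{\Sp_4}\oplus T(\HSpin_{10}\otimes std_{\GL_1})$\\\hline
$6$&$\Sp_6$&$std_{12}\otimes std_{\Sp_6}\oplus\HSpin_{12}$\\\hline
\end{tabular}
\end{center}
\end{thm}

These representations are too large to be multiplicity free. They extend Models (11.6), (12.2) and (11.4) of \cite{K,MWZ}.

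\subsection{Earlier work}
For spherical varieties, unramified factors were computed by Ichino--Ikeda \cite{II}, Sakellaridis \cite{S}, Wan--Zhang \cite{WZ} and Sakellaridis--Wang \cite{SW}; see also the recent work of Boisseau \cite{Bo}. These methods rest on an open Borel orbit, which our data need not have. Chen--Venkatesh \cite{CV} and Cauchi--Chen--Gutierrez Terradillos \cite{CCG} have fitted individual singular Rankin--Selberg integrals into the duality.

The shape of \eqref{rho1} comes from physics. The series for $I$ is the monopole formula with Hall--Littlewood polynomials \cite{CHMZ}. In that language $\kappa$ is twice the dimension of a monopole operator, and $n_0$ is the dimension of the Coulomb branch. Gaiotto and Witten \cite{GW} argue that monopoles with $\kappa=1$ are free fields. Identities such as those of Theorem \ref{main3} are expected for the free-field fixtures of type $D$ \cite{CD}. Our proofs use none of this.

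Proposition \ref{EP} is a relative version of the formula for the depth zero projector in \cite{MS,BKV}, which goes back to \cite{SS}. Lemma \ref{eigen} is close to \cite{Pr}. The reading of Macdonald's formula as an Euler class in Lemma \ref{gram} follows Reeder \cite{Re}.

\subsection{Organization of the paper}
Section 2 explains the strategy and studies the series for $I$. Section 3 proves a formula for $1/I$, and Section 4 contains the global argument. Theorems \ref{main1}, \ref{main2} and \ref{main3} are proved in Sections 5, 6 and 7.

\section{Our strategy}

\subsection{Outline}
It is easy to see that $I$ is a rational function whose denominator is a product of binomials. The difficulty is to control its zeros. Let $\ell$ be the invariant form on $V$ with $\ell(v^\circ)=1$. We first write $1/I$ as a finite sum of products of values of $\ell$ and of its analogue on $\tilde V$.

We then show that these values are Laurent polynomials in $x$. For this we put the same vector $v$ at all $q$ finite rational points of $\BP^1$ over $\BF_q$. The global period equals $c\cdot\ell(v)^q$, where $c$ has bounded degree, so for large $q$ the function $\ell(v)$ cannot have a pole. The same argument at a prime dividing $q-1$ gives Theorem \ref{main2}.

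\subsection{Notation and convention}
Let $\Lambda=X_*(T_1)$, and let $R=\BC[\Lambda]$ be the ring of Laurent polynomials in $x$. The Weyl groups of $G,G_1,H$ are $W,W_1,W_H$, and $W(t)$ denotes a Poincar\'e polynomial. Put $K_H=H(\CO)$, $\BG=G\times\Sp(S)$ and
$$\delta(x)=\prod_{\alpha\in\Phi_1^+}(1-x^{-\check\alpha}),\qquad d(x)=\prod_{\alpha\in\Phi_1^+}(1-u^2x^{\check\alpha}).$$

Fix a finite symmetric $W_H$-stable set $\Psi\subset X^*(T_H)$ that spans and contains the roots of $H$ and the nonzero restrictions of the roots of $\BG$. Its hyperplanes cut $\mathfrak a=X_*(T_H)\otimes\mathbb R$ into a fan. A \emph{ray} is the primitive generator $\nu$ of an $H$-dominant one-dimensional cone. We say that $\mu$ is \emph{$C$-deep for $\nu$} if it lies in an $H$-dominant closed cone containing $\nu$, and $\pair{\beta,\mu}\ge C$ for all $\beta\in\Psi$ with $\pair{\beta,\nu}>0$. We write $\mathsf T_\nu$ for the shift by $\nu$.

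\subsection{The series for $I$}
For dominant $\lambda$, Macdonald's formula \cite{Mac} gives the spherical function of $G$ as
\begin{equation}\label{mac}
\phi_s(\lambda)=\frac{u^{\pair{2\varrho,\lambda}}}{W(u^2)}\sum_{w\in W}w\Big(s^\lambda\prod_{\alpha>0}\frac{1-u^2s^{-\check\alpha}}{1-s^{-\check\alpha}}\Big).
\end{equation}
The group $K_H$ fixes the spherical vector of $\omega$, since it acts on that line by a character trivial on $B_H(\CO)$. With $s=(x,y\,h(u))$, the Cartan decomposition gives
\begin{equation}\label{series}
I=\sum_{\mu\ H\text{-dominant}}m(\mu)\,\phi_s(\mu^+)\,u^{\frac12\sum|\pair{\beta,\mu}|},\qquad
m(\mu)=u^{-\sum|\pair{\alpha,\mu}|}\frac{W_H(u^2)}{W_{H,\mu}(u^2)}.
\end{equation}

Expand the numerator in \eqref{mac}. The sum over $W$ becomes the character of $V_\lambda$, plus a bounded number of terms $\pm u^{2j}\operatorname{ch}V_{\lambda'}$ with $j\geq1$ and $\lambda'\le\lambda$. So the $\mu$-th term of \eqref{series} is at most $u^{\kappa(\mu)}$ times a polynomial in $|\mu|$. As $u\to0$ it equals $u^{\kappa(\mu)}(\operatorname{ch}V_\mu^{\rm top}+O(u))$. Hence, uniformly for unitary $(x,y)$,
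\begin{equation}\label{first}
I=1+u\operatorname{ch}\hat\rho_1(x,y)+O(u^2),
\end{equation}
where $\hat\rho_1$ is defined by \eqref{rho1}.

The same bound applies to translates of $v^\circ$ and to all vectors of $\omega$. So $\CI$ converges absolutely and is continuous in $(x,y)$. For an Eulerian datum it therefore has rank at most one for \emph{all} unitary $(x,y)$.

\begin{lem}\label{sum}
Let $a$ be a function on the $H$-dominant cocharacters whose sum converges, either absolutely or coefficientwise as a formal series in $x$. Suppose that for every ray $\nu$ there is a polynomial $p_\nu$ with $p_\nu(\mathsf T_\nu)a(\mu)=0$ whenever $\mu$ is $C$-deep for $\nu$. Then $\prod_\nu p_\nu(1)\cdot\sum_\mu a(\mu)$ is a finite combination of values of $a$. The coefficients of this combination are universal integer polynomials in the coefficients of the $p_\nu$.
\end{lem}
\begin{proof}
Triangulate the fan without adding rays. The dominant cocharacters then form a finite disjoint union of sets $\mu_0+\sum_{\nu\in E}\BZ_{\ge0}\nu$. Here $E$ is a set of independent rays in a cone containing $\mu_0$, and $\mu_0$ is $C$-deep for each $\nu\in E$. On such a set, sum over one $\nu$ at a time. The sum telescopes, because $p_\nu(\mathsf T_\nu)-p_\nu(1)$ is divisible by $\mathsf T_\nu-1$.
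\end{proof}

By \eqref{mac}, the lemma applies to \eqref{series} with
$$p_\nu(X)=\prod_{w\in W}\big(X-u^{\kappa(\nu)+\pair{h,\nu^++w\nu}}(x,y)^{w\nu}\big).$$
Put $D=\prod_\nu p_\nu(1)$. We conclude that $I=I(x,y,u)$ is a rational function independent of $F$, and
\begin{equation}\label{rat}
W(u^2)\,D\,I\in\BZ[x^{\pm1},y^{\pm1},u^{\pm1}].
\end{equation}
Each factor of $D$ has the form $1-u^kx^\lambda y^\tau$. Here $k>0$, because $h$ is conjugate to $-h$. Also $\lambda$ is primitive in $\Lambda$, because $H$ is embedded in $G_1$.

\begin{rmk}
When $S=0$, multiplicity one over all $p$-adic fields also implies that the datum is Eulerian. Indeed, on vectors of a given level, the Cartan decomposition expresses $\CI$ through the Hecke algebra of that level. By \cite{Kaz}, this algebra is the same for $\BF_q((\varpi))$ and for a sufficiently ramified $p$-adic field.
\end{rmk}

From now on the datum is strongly tempered and Eulerian, and $F=\BF_q((\varpi))$ with $q$ a large power of $q_0$. By \eqref{first}, $I$ does not vanish at unitary points. We put
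$$\ell=\CI(\cdot,\tilde v^\circ)/I,\qquad\tilde\ell=\CI(v^\circ,\cdot)/I,\qquad\text{so that }\ \CI=I\cdot\ell\otimes\tilde\ell.$$

\section{An Euler--Poincar\'e formula}

The space $V$ is an admissible projective representation of $\BG(F)$. Pro-$p$ subgroups act on it linearly, since they lift uniquely to the metaplectic double cover.

Let $\mathcal X$ be the extended building of $H(F)$, with standard apartment $\mathfrak a$. It maps equivariantly to the building of $\BG(F)$. For $\xi\in\mathcal X$, let $\sfp_\xi$ be the operator of averaging over the pro-unipotent radical of the parahoric subgroup of $\BG(F)$ at the image of $\xi$.

The hyperplanes $\pair{\beta,\cdot}=j$, for $\beta\in\Psi$ and $j\in\BZ$, cut $\mathfrak a$ into bounded cells. Their translates decompose $\mathcal X$ into cells $\sigma$, which form finitely many $H(F)$-orbits. The operator $\sfp_\xi$ is constant on each cell, and we call it $\sfp_\sigma$. Let $H_\sigma$ be the stabilizer of $\sigma$, and put $V_0=\sum_\sigma\sfp_\sigma V$.

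\begin{prop}\label{EP}
For every $H(F)$-invariant linear form $\ell'$ on $V$ and every $v\in V_0$,
$$\ell'(v)=\sum_{\sigma\bmod H(F)}\frac{(-1)^{\dim\sigma}}{\vol H_\sigma}\,\CI(v,\ell'\circ\sfp_\sigma).$$
\end{prop}
\begin{proof}
Note that $\ell'\circ\sfp_\sigma\in\tilde V$. We may assume that $v=\sfp_{\xi_0}v$ with $\xi_0\in\mathfrak a$. By averaging, we may also assume that $v$ is fixed by the parahoric subgroup $K'\subset H(F)$ at $\xi_0$. Then $\varphi(\xi)=\ell'(\sfp_\xi v)$ is $K'$-invariant. A closed chamber $\mathcal C\subset\mathfrak a$ with vertex $\xi_0$ for the Weyl group of $K'$ is a strict fundamental domain for $K'$ on $\mathcal X$. Let $n(\xi)$ be the cardinality of $K'\xi$.

Consider a half-line $\xi_t=\xi_0+t\zeta$ in $\mathcal C$. We claim that $n(\xi_t)$ and $\varphi(\xi_t)$ are left continuous step functions of $t>0$. The stabilizer of $\xi_t$ in $K'$ is determined by the affine roots of $H$ that are $\ge0$ at both $\xi_0$ and $\xi_t$. Each such condition holds on an interval closed on the right, which proves the claim for $n$. By the Iwahori factorization, $\sfp_{\xi_t}\sfp_{\xi_0}$ is determined by the affine roots of $\BG$ that increase along $\zeta$ and are $>0$ at $\xi_t$. Each such condition has the form $t>t_0$, which proves the claim for $\varphi$.

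Let $\Omega_j=\{\xi\in\mathcal C:|\pair{\beta,\xi}|\le j\text{ for all }\beta\in\Psi\}$ with $j$ large. It is a compact convex union of cells. Integrate with respect to the compactly supported Euler characteristic $\chi$. An open cell $\sigma$ has mass $(-1)^{\dim\sigma}$, and an interval $(a,b]$ has mass zero. By Fubini's theorem along the half-lines from $\xi_0$,
$$\sum_{\sigma\subset K'\Omega_j}(-1)^{\dim\sigma}\ell'(\sfp_\sigma v)=\int_{\Omega_j}n\varphi\,d\chi=\varphi(\xi_0)=\ell'(v).$$
Finally, $\ell'(\sfp_{g\sigma}v)=\pair{g^{-1}v,\ell'\circ\sfp_\sigma}$ for $g\in H(F)$. So the sum over all cells converges absolutely, and the formula follows by letting $j\to\infty$.
\end{proof}

Since $\CI$ has rank one, the proposition has two consequences. First, \emph{every invariant form on $V$ is a multiple of $\ell$ on $V_0$}. Second, taking $\ell'=\ell$ and $v=v^\circ$ gives
\begin{equation}\label{inv}
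\frac1I=\sum_{\sigma\bmod H(F)}\frac{(-1)^{\dim\sigma}}{\vol H_\sigma}\,\tilde\ell(\ell\circ\sfp_\sigma).
\end{equation}

\section{Periods on the projective line}

Let $z$ be the coordinate on $\BP^1$ over $\BF_q$, and let $X=\BP^1(\BF_q)$. For $a\in X$ let $F_a$ be the completion, with uniformizer $z-a$, or $\varpi_\infty=1/z$. Put $F_X=\prod_{a\in X}F_a$, and let $\CO_X$ be the ring of functions regular outside $X$. The $G$-bundles on $\BP^1$ are the bundles $\mathcal E_\lambda$ defined by $\lambda(\varpi_\infty)$ for dominant $\lambda$. A superscript ``$-$'' denotes the substitution $u\mapsto u^{-1}$.

\subsection{Eigenforms}
\begin{lem}\label{eigen}
For $s\in\hat T$, define $f_s(\mathcal E_\lambda)=\phi_s^-(\lambda)$, with $s$ held fixed in the substitution. For every $a\in X$, the translates of $f_s$ under $G(F_a)$ span the irreducible unramified representation with parameter $s$.
\end{lem}
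\begin{proof}
The group $\mathrm{PGL}_2(\BF_q)$ fixes every isomorphism class of bundles, so we may take $a=\infty$. Let $\mathcal J$ be the standard Iwahori subgroup and $\widetilde W$ the extended affine Weyl group. By the Bruhat and Birkhoff decompositions, the sets
$$G(\CO)\backslash G(F_\infty)/\mathcal J\quad\text{and}\quad G(\BF_q[z])\backslash G(F_\infty)/\mathcal J$$
are both identified with $W\backslash\widetilde W$.

The Iwahori--Hecke algebra $\mathcal H$ is generated by the elements of length zero and the idempotents $\mathsf e_r$ of the simple affine reflections $r$. Suppose that $wr$ is longer than $w$. On functions on the two sets, the common value of $\mathsf e_rf$ at $w$ and $wr$ is respectively
$$\frac{f(w)+qf(wr)}{1+q}\quad\text{and}\quad\frac{qf(w)+f(wr)}{1+q}.$$
These formulas are exchanged by $q\mapsto q^{-1}$. The Kazhdan--Lusztig involution inverts $u$. It fixes the $\mathsf e_r$, the elements of length zero, and Bernstein's basis of the center \cite[\S8]{Lu}. So it identifies the second module with the first module at the parameter $q^{-1}$. Under this identification $f_s$ is the spherical function with parameter $s$.

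At either parameter, the first module is the dual of $\mathsf e_{G(\CO)}\mathcal H$. So each nonzero submodule contains a nonzero spherical vector, and a spherical function generates a simple module. A smooth representation generated by its $\mathcal J$-fixed vectors is irreducible if these form a simple module \cite{Bor}. This proves the lemma.
\end{proof}

\subsection{The global period}
Fix a unitary $y$, and let $x$ be a variable. Let $\Ind(x)$ be the universal unramified principal series of $G_1(F)$ over $R$. Let $\CV\subset\Ind(x)\otimes\Pi_y\otimes\omega$ be the $R$-span of the vectors $gv_G^\circ\otimes\Phi$, where $g\in G(F)$, $v_G^\circ$ is the spherical vector of the first two factors, and $\Phi\in\omega$. The module $\CV$ specializes to $V$ wherever the principal series is irreducible. Put $\CV_0=\sum_\sigma\sfp_\sigma\CV$.

Define the additive character of $F_X$ by the residues of $dz$. The theta functional is the sum over $(S/\mathsf L)(\CO_X)$. By Poisson summation, $\Gamma=H(\CO_X)$ acts on it by a character. This character is trivial on $B_H(\CO_X)$. The conjugates of this subgroup generate $\Gamma$, because $\CO_X$ is Euclidean. So the theta functional is $\Gamma$-invariant.

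The form $dz$ has a double pole at $\infty$, so the spherical vector there is the characteristic function of $\varpi_\infty(S/\mathsf L)(\CO)$. Counting polynomials, we find that the spherical theta function has the value $u^{-\frac12\sum|\pair{\beta,\mu}|}$ at $\mu(\varpi_\infty)$.

Take vectors $v_a\in\CV$ for $a\in\BF_q$, and the spherical vector at $\infty$. Use Lemma \ref{eigen} with $s=(x,y\,h(u))$ and generic $x$, and multiply by the theta series. This attaches to $(v_a)$ an $R$-valued function $\varphi$ on $\Gamma\backslash H(F_X)$. The construction is $R$-multilinear and equivariant.

By \eqref{mac}, the monomials of $\delta(x)f_s(\mathcal E_\lambda)$ lie within a bounded distance of the $W_1$-orbit of the first component of $\lambda$. Since $H$ is embedded in $G_1$, each coefficient of $\delta(x)\varphi$ has compact support. So we can define a formal series
$$\CP\big((v_a)\big)=D^-\cdot\int_{\Gamma\backslash H(F_X)}\delta(x)\varphi(g)\,dg.$$
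It is invariant under each $H(F_a)$ with $a\in\BF_q$.

We give the trivial bundle mass one. The bundle defined by $\mu$ then has mass $|H(\BF_q)|/|\mathrm{Aut}\,\mathcal E_\mu|=m^-(\mu)$. If all the $v_a$ are $K_H$-fixed, then
\begin{equation}\label{glob}
\CP\big((v_a)\big)=D^-\sum_\mu m^-(\mu)\,\delta(x)\,\varphi(\mu(\varpi_\infty)).
\end{equation}

\begin{lem}\label{poly}
The series $\CP((v_a))$ lies in $R$. Its value on the spherical vectors is $c=D^-\delta\,I^-$.
\end{lem}
\begin{proof}
After averaging, we may assume that the $v_a$ are $K_H$-fixed. For generic $x$ we have $\varphi(\mu(\varpi_\infty))=L(\mu(\varpi_\infty)v^\circ)$, where $L$ is a linear form on the local representation at $\infty$. This form is invariant under the unipotent elements of a principal congruence subgroup $\Gamma'\subset\BG(\BF_q[z])$.

Fix a ray $\nu$, and let $U\subset\BG$ be the unipotent subgroup whose roots are negative on $\nu$. On the Jacquet module along $U$, the element $\nu(\varpi_\infty)$ is killed by the polynomial
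$$p(X)=\prod_{w\in W}\big(X-u^{-\pair{2\varrho,\nu^+}-\frac12\sum|\pair{\beta,\nu}|}s^{w\nu}\big).$$
This follows from the geometric lemma for $G$, and from the fact that the Jacquet module of $\omega$ is given by evaluation at zero. So the integral of $v'=p(\nu(\varpi_\infty))v^\circ$ over a large compact subgroup of $U(F_\infty)$ vanishes.

The vector $v'$ is fixed by an open subgroup $U_0\subset U(F_\infty)$ independent of $x$. If $\mu$ is deep enough for $\nu$, then
$$U(F_\infty)=(\Gamma'\cap U)\cdot\mu(\varpi_\infty)U_0\mu(\varpi_\infty)^{-1}.$$
To see this, filter $U$ by vector groups, and note that $F_\infty$ is the sum of any nonzero ideal of $\BF_q[z]$ and a large ball. It follows that $L(\mu(\varpi_\infty)gv')$ is independent of $g\in U(F_\infty)$. So $L(\mu(\varpi_\infty)v')=0$.

The elements $y\,h(u)$ and $y\,h(u^{-1})$ are conjugate. So the summand of \eqref{glob} satisfies the hypothesis of Lemma \ref{sum} with the polynomials $p_\nu^-$. This proves the first claim. For spherical vectors, the summand is $\delta(x)$ times the summand of \eqref{series} with $u$ inverted. The universality in Lemma \ref{sum} gives the second claim.
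\end{proof}

\begin{prop}\label{test}
For fixed $y$ and all large $q$, we have $\ell(v)\in R$ for every $v\in\CV_0$. The same holds for $\tilde\ell$.
\end{prop}
\begin{proof}
By \eqref{rat}, $W(q)c$ is a specialization of one fixed Laurent polynomial in $x,y,u$. By \eqref{first}, it is nonzero for the given $y$ and all but finitely many $q$. So the multiplicities of the irreducible factors of $c$ in $R$ are bounded independently of $q$.

Specialize $x$ to a generic unitary point. In each variable $\CP$ is an invariant form on $V$, hence a multiple of $\ell$ on $V_0$. Therefore
\begin{equation}\label{power}
\CP(v,v^\circ,\dots,v^\circ)=c\,\ell(v),\qquad\CP(v,\dots,v)=c\,\ell(v)^q.
\end{equation}
The first identity shows that $\ell(v)$ is a rational function of $x$. By the second, a pole of $\ell(v)$ would be a zero of $c$ of order at least $q$. This is impossible for large $q$. The argument for $\tilde V$ is identical.
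\end{proof}

\section{Proof of Theorem \ref{main1}}

Put $Q=d(x)d(x^{-1})/I$.

\subsection{The function $Q$ is a Laurent polynomial in $x$}
Fix a unitary $y$ and a large $q$, and let $\mathfrak p$ be an irreducible divisor of $\hat T_1$. If some $w\ne1$ in $W_1$ fixes $\mathfrak p$ pointwise, then $\mathfrak p$ contains unitary points. There $I$ is regular and nonzero, so $Q$ has no pole along $\mathfrak p$.

Otherwise the generic point of $\mathfrak p$ is regular. For regular $x$, the spherical vector generates the principal series if and only if $d(x)\ne0$ \cite{Ca,Kat}. We claim that, after localizing at $\mathfrak p$, the submodule generated by the spherical vector contains $d(x)\Ind(x)$.

If $d$ does not vanish on $\mathfrak p$, this follows from Nakayama's lemma. If it does, then $d(w_0x)=d(x^{-1})$ does not, so $\Ind(w_0x)$ is generated at $\mathfrak p$ by its spherical vector. Let $\mathcal N:\Ind(x)\to\Ind(w_0x)$ be the intertwining operator that preserves spherical vectors. Then $d(x)\mathcal N$ is regular \cite{Ca}. The claim follows by writing $d(x)v=\mathcal N^{-1}(d(x)\mathcal Nv)$.

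In the compact picture, choose dual bases $v_i,\tilde v_i$ of $\sfp_\sigma V$ and $\sfp_\sigma\tilde V$ that do not depend on $x$. By the claim and Proposition \ref{test}, the functions $d(x)\ell(v_i)$ and $d(x^{-1})\tilde\ell(\tilde v_i)$ are regular along $\mathfrak p$. Since $\tilde\ell(\ell\circ\sfp_\sigma)=\sum_i\ell(v_i)\tilde\ell(\tilde v_i)$, formula \eqref{inv} shows that $Q$ is regular along $\mathfrak p$.

The pairs $(y,u)$ just considered are Zariski dense. Hence $Q\in\BQ(y,u)[\Lambda]$.

\subsection{The moving factors}
By \eqref{rat}, $Q$ divides $D\,d(x)d(x^{-1})$ in $\BQ(y,u)[\Lambda]$. The irreducible factors of this product are of two kinds. They are $1-u^kx^\lambda y^\tau$ with $k>0$ and $\lambda$ primitive, and
$$1+ux^\lambda=\frac{1-u^2x^{2\lambda}}{1-ux^\lambda}\quad\text{with $2\lambda$ a coroot}.$$
Since $Q\to1$ as $u\to0$, we obtain a finite product
\begin{equation}\label{Q}
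Q=Z(y,u)\prod_{k>0,\ \lambda\ne0,\ \tau}(1-u^kx^\lambda y^\tau)^{n(k,\lambda,\tau)},\qquad Z(y,0)=1.
\end{equation}
Here $n(k,\lambda,\tau)\ge0$ for $k\ge2$. By \eqref{first}, $n(1,\lambda,\tau)$ is the multiplicity of $(\lambda,\tau)$ in $\hat\rho_1$, so it is nonnegative too.

\subsection{The remaining factor}
The unramified Plancherel measure of $G_1(F)$ is
$$\frac{W_1(u^2)}{|W_1|}\,\frac{\delta(x)\delta(x^{-1})}{d(x)d(x^{-1})}\,dx.$$
Integrating the spherical function against it gives the characteristic function of $G_1(\CO)$. Since $H(F)\cap G_1(\CO)=K_H$, the integral of $I$ against it is $1$. Thus
\begin{equation}\label{Z}
Z(y,u)=\frac{W_1(u^2)}{|W_1|}\int\frac{\delta(x)\delta(x^{-1})\,dx}{\prod(1-u^kx^\lambda y^\tau)^{n(k,\lambda,\tau)}}.
\end{equation}
The integral is an integer combination of Hilbert series of weight spaces in a polynomial ring. These weight spaces are finitely generated modules over the ring of $\hat T_1$-invariants. So the denominator of $Z$ divides a product of binomials $1-u^ky^\tau$ with $k>0$.

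On the other hand, $D\,d(x)d(x^{-1})$ has no irreducible factor independent of $x$. So \eqref{rat} and \eqref{Q} show that $W(u^2)/Z$ is a Laurent polynomial. Hence both the numerator and the denominator of $Z$ divide products of such binomials. Since $Z(y,0)=1$, it follows that $Z$ is a finite product of factors $(1-u^ky^\tau)^{\pm1}$.

We have $L(1,\pi_x,\Ad)^{-1}=(1-u^2)^{\rk G_1}d(x)d(x^{-1})$. So $I\cdot L(1,\pi_x,\Ad)$ is a finite product of factors $(1-u^kx^\lambda y^\tau)^{\pm1}$ with $k>0$. The exponents in such a product are unique. They are therefore invariant under the Weyl group of $\hat G_1\times\hat Z^\circ$, and they define the virtual representations $\hat\rho_k$. Formula \eqref{rho1} follows from \eqref{first}.

\subsection{The symplectic form}
Let $\mu^*$ be the $H$-dominant conjugate of $-\mu$. Then $\kappa(\mu^*)=\kappa(\mu)$, and $V^{\rm top}_{\mu^*}$ is dual to $V_\mu^{\rm top}$. So it suffices to treat a summand of \eqref{rho1} with $\mu=\mu^*$.

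In that case $V_\mu$ is self-dual of sign $(-1)^{\pair{2\varrho,\mu^+}}$. The space $V_\mu^{\rm top}$ is the multiplicity space of $\mathrm{Sym}^{\pair{h,\mu^+}}$ in $V_\mu$, so it is self-dual of sign $(-1)^{\pair{2\varrho-h,\mu^+}}$. All characters of $H$ vanish on $\mu$. By the anomaly condition, $\frac12\sum|\pair{\beta,\mu}|$ is even. The sign is therefore $(-1)^{\kappa(\mu)}=-1$. This proves Theorem \ref{main1}.\qed

\section{Proof of Theorem \ref{main2}}

In this section $y=1$, $r=\rk H$ and $b=\dim\CB_e$. Let $n$ be the total number of moving weights. Let $o$ be the order of vanishing of $I(x,1,u)$ along $u=1$, for generic $x$. By \eqref{Q}, the function $I(1,1,u)$ vanishes at $u=1$ to order $o+|\Phi_1|-n$. We will show that this order is at least $-r$, and that $o\le r+2b$. Together these give $n\le n_0$.

\begin{lem}\label{pole}
We have $I(1,1,u)=O((1-u)^{-r})$ as $u\to1^-$.
\end{lem}
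\begin{proof}
Put $u=\exp(-\eta)$ and $s=\exp(-\eta(h+2t\varrho))$. The sum in \eqref{mac} is an entire function of $t$. On a small circle $|t|=t_0$, the products over $\alpha$ are bounded uniformly as $\eta\to0$. The maximum principle gives, at $t=0$,
$$|\phi_s(\lambda)|\le C\exp\big(-\eta\pair{2\varrho-h-2t_0\varrho,\lambda}\big).$$
For small $t_0$, the $\mu$-th term of \eqref{series} is thus $O(\exp(-C'\eta|\mu|))$ with $C'>0$. Now sum over $\mu$.
\end{proof}

For $f\in\BZ[\hat T]$, let $\theta_f\in\mathcal H$ be the Bernstein element and $\theta_f^*$ its transpose.

\begin{lem}\label{gram}
There are monomials $f_i$, and functions $\gamma_{ij}\in\BQ(x,u)$ with poles of order at most $2b$ along $u=1$, with the following property. For all large $q$ and generic $x$, the identity operator of $(\pi_x\otimes\Pi_1)^{\mathcal J}$ is $\sum\gamma_{ij}\,\theta_{f_i}v_G^\circ\otimes\theta^*_{f_j}\tilde v_G^\circ$.
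\end{lem}
\begin{proof}
The vectors $\theta_fv_G^\circ$ and $\theta^*_{f'}\tilde v_G^\circ$ span the spaces of $\mathcal J$-fixed vectors. By \eqref{mac}, their pairing is $\Theta(ff')$, where
$$\Theta(f)=\frac1{W(u^2)}\sum_{w\in W}w\Big(f(s)\prod_{\alpha>0}\frac{1-u^2s^{-\check\alpha}}{1-s^{-\check\alpha}}\Big),\qquad s=(x,h(u)).$$
So we must bound the inverse Gram matrix of this pairing modulo its radical, over the local ring at $u=1$. The pairing is a tensor product over $G_1$ and $G_2$. For $G_1$ it has the maximal rank $|W_1|$ at $u=1$, so there is no pole.

For $G_2$, put $u=\exp(-\eta)$ and expand in power series on the Lie algebra of $\hat T_2$. Up to multiplication of $f$ by a unit, $\Theta$ becomes
$$\Theta_0(f)=\sum_ww\Big(f\prod_{\alpha>0}\frac{\check\alpha+2\eta}{\check\alpha}\Big)(-\eta h).$$
Let $\BG_m$ act on $\CB$ through $h$. By the localization formula, $\Theta_0(f)$ is the equivariant integral over $\CB$ of $f$ times the Euler class of a twist of the tangent bundle. The nilpotent element of $e$ gives an invariant section of this bundle, with zero locus $\CB_e$. So $\Theta_0(f)$ depends only on the image of $f$ in $H^*_{\BG_m}(\CB_e)^{\hat Z}$.

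The variety $\CB_e$ has no odd cohomology \cite{DLP}. By our hypothesis and Nakayama's lemma, $H^*_{\BG_m}(\CB_e)^{\hat Z}$ is spanned over $\BQ[\eta]$ by the images of polynomials of degree at most $b$. So the quotient by the radical has a homogeneous basis of degrees $b_i\le b$. Since $\Theta_0$ is homogeneous of degree zero, the Gram matrix is $(C_{ij}\eta^{b_i+b_j})$, with $(C_{ij})$ an invertible constant matrix. Its inverse has a pole of order at most $2b$. Over a local ring, a basis can also be chosen among the monomials, and the bound is unchanged.
\end{proof}

\begin{lem}\label{adic}
We have $o\le r+2b$.
\end{lem}
\begin{proof}
Take a large prime $l$, and a large $q=q_0^{2j}$ with $q_0^j\equiv1\pmod l$. Extend the $l$-adic valuation to $\BC$, normalized by $\ord(q-1)=1$, and then to $\BC(\Lambda)$ by the Gauss valuation. For $l$ large, the valuations of $I$, $c$ and the $\gamma_{ij}$ equal their orders along $u=1$. Put $M=\ord c$. It does not depend on $l$ or $q$.

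We work over $\BC(\Lambda)$. Call a vector \emph{integral} if it is a combination, with integral coefficients, of vectors $gv_G^\circ\otimes\Phi$ with $\Phi$ integer valued for $\ord$. The explicit formulas for the Weil representation show that integral vectors are preserved by $K_H$ and by the operators $\sfp_\sigma$.

\emph{Step 1: values of $\ell$.} Let $v\in V_0$ be integral and $K_H$-fixed. Since $W(q)\equiv|W|$ is a unit, each coefficient of \eqref{glob} is a finite sum of integral terms. So \eqref{power} gives $\ord\ell(v)\ge-M/q$.

We have $|H(\BF_q)|=q^*(q-1)^rW_H(q)$. So an open subgroup of $K_H$ containing $T_H(\CO)$ has index prime to $l$. Averaging, we see that the same bound holds if $v$ is only $T_H(\CO)$-fixed. For an arbitrary integral $v\in V_0$, a further average over $T_H(\CO)$ gives $\ord\ell(v)\ge-r-M/q$. The same bounds hold for $\tilde\ell$.

\emph{Step 2: the projectors.} Let $\sigma\subset\mathfrak a$. We claim that $(q-1)^{2b}\sfp_\sigma\in V\otimes\tilde V$ is a sum of tensors of integral vectors.

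For the factor $\omega$ this is clear, since we average over a pro-$p$ group. For the factor $G$, let $G_\sigma$ be the parahoric subgroup and $W_\sigma$ its Weyl group. Let $\mathcal J'\subset G_\sigma$ be an Iwahori subgroup, with idempotent $\mathsf e$. The vectors fixed by the radical of $G_\sigma$ form a sum of constituents of $\Ind_{\mathcal J'}^{G_\sigma}1$. On them, the element $\sum_{g\in G_\sigma/\mathcal J'}g\,\mathsf e\,g^{-1}$ commutes with $G_\sigma$. It acts on $\mathcal J'$-fixed vectors as
$$C=\sum_{w\in W_\sigma}q^{-\operatorname{length}(w)}T_wT_{w^{-1}}.$$
So the projector is $\sum_gg\,C^{-1}\mathsf e\,g^{-1}$. Since $C\equiv|W_\sigma|$ modulo $q-1$, the inverse $C^{-1}$ is an integral combination of the $T_w$. The claim now follows from Lemma \ref{gram}.

\emph{Step 3.} The vector $(q-1)^{r+2b}\,\ell\circ\sfp_\sigma\in\tilde V_0$ is fixed by $T_H(\CO)$. By Steps 1 and 2, it is integral up to a scalar of valuation $-M/q$. Applying Step 1 again gives
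$$\ord\tilde\ell(\ell\circ\sfp_\sigma)\ge-r-2b-2M/q.$$
The volumes of the $H_\sigma$ are units, because they are built from powers of $q$, Poincar\'e polynomials at $q$, and divisors of $|W_H|$. So \eqref{inv} gives $o\le r+2b+2M/q$. Now let $q\to\infty$.
\end{proof}

This proves that $n\le n_0$. If $\hat\rho_1$ has $n_0$ moving weights, then only factors with $k=1$ occur in \eqref{Q}. Formula \eqref{Z} is then the Molien--Weyl formula for the invariants of $\hat\rho_1$. The weights that are not moving contribute the same factor to $L(1/2,\hat\rho_1)$ and to $\mathcal Z$. Since $\Delta_{G_1}^{-1}=(1-u^2)^{\rk G_1}W_1(u^2)$, we obtain \eqref{exact}. The last assertion follows from Section 5.3.\qed

\section{Proof of Theorem \ref{main3}}

\subsection{The count}
For dominant $\mu$ we have $\kappa(\mu)=\pair{2\varrho_H-h_1-h_2,\mu}$. In the standard coordinates $\varepsilon_i$,
$$2\varrho_H-h_1=(2^{n-2},0,0),\qquad h_2=(1^{2n-6},0^{6-n}).$$
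The table gives the values of $\kappa$ on the fundamental coweights, and the resulting dimensions.
\begin{center}
\begin{tabular}{|c|c|c|c|c|}\hline
$n$&$\kappa$&$\dim\hat\rho_1$&$\dim\CB_e$&$n_0$\\\hline
$4$&$1,2,1,1$&$16+16+16$&$1+7$&$48$\\\hline
$5$&$1,2,3,1,1$&$40+16+16$&$1+10$&$72$\\\hline
$6$&$1,2,3,4,2,1$&$72+32$&$1+15$&$104$\\\hline
\end{tabular}
\end{center}
So the datum is strongly tempered, and \eqref{rho1} gives the stated representations. All their weights are moving, and there are $n_0$ of them. It remains to check the two hypotheses of Theorem \ref{main2}.

\subsection{The Springer fibers}
The element $e_1$ is subregular. Its Springer fiber is a Dynkin curve, and the restriction map from the flag variety is onto.

For $e_2$, let $\hat M\hat U$ be the Jacobson--Morozov parabolic subgroup. The nilpotent element is a nondegenerate alternating form $\langle\ ,\ \rangle$ on $\BC^{2n-6}$, and it is fixed by $\hat U$. Each $\hat M\hat U$-orbit in the flag variety is an affine bundle over the flag variety of $\hat M$. The Springer fiber meets this orbit in the full preimage of a subvariety $Y$. This subvariety is defined by conditions $\langle E_i,E_j\rangle=0$ on a flag $E_\bullet$ in $\BC^{2n-6}$.

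Choose $E_1,E_2,\dots$ in turn. At each step we choose a line in a bundle $E_j^\perp/E_{i-1}$ of constant rank. So $Y$ is empty or a tower of projective bundles, and its cohomology is generated by classes from the flag variety. Hence the Borel--Moore homology of each piece injects into that of the orbit, and all these groups lie in even degrees. It follows that the homology of $\CB_{e_2}$ injects into that of the flag variety, as required.

\subsection{Multiplicity one}
We have $\Pi_y=\Pi_{\min}\otimes\Pi'_y$, where $\Pi'_y$ is a direct summand of a unitary degenerate principal series $\Ind_P^Hy$. We may take the positive roots of the Levi subgroup $L$ of $P$ to be $\beta_i=\varepsilon_{2i-1}+\varepsilon_{2i}$ for $i\le n-3$. Let $N_L$ be the product of their root groups.

Filter $\pi_x\otimes\Ind_P^Hy$ by the orbits of $H$ on the product of the two flag varieties. Each orbit contributes at most $\Hom_{T_HN'}(\Pi_{\min},\chi)$ to the space of invariant forms. Here $N'\supset N_L$ is a unipotent group generated by root groups, and $\chi$ is a character of $T_H(F)$ that is generic when $x$ is. We have $N'=N_L$ only for the open orbit. So it suffices to show that, for generic $\chi$, this space has dimension at most one if $N'=N_L$, and is zero otherwise.

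By the unramified theta correspondence \cite{Ra}, \cite[Chapter 5]{MVW}, an unramified twist of $\Pi_{\min}$ is a quotient of the $\SL_2(F)$-coinvariants of $\mathcal S((F^2)^n)$. In this model $\GL_n$ acts linearly, and the root group of $\varepsilon_j+\varepsilon_k$ acts by multiplication by $\psi(t\det(a_j,a_k))$. A form as above therefore gives a distribution on $(F^2)^n$ with two properties:
\begin{itemize}
\item it is supported where $a_{2i-1}$ and $a_{2i}$ are linearly dependent for all $i\le n-3$;
\item it transforms by a generic character under $\GL_2(F)\times(F^\times)^n$, taken modulo the scalars that act trivially.
\end{itemize}

The indices form three blocks, namely $n-3$ pairs and $6-n$ singletons. So this group has finitely many orbits on the support. There is one open orbit, where all $a_j\ne0$ and the three blocks span distinct lines. On any other orbit, either some $a_j$ vanishes or there are at most two lines. The stabilizer then contains a one-parameter subgroup on which a generic character is nontrivial. Hence the distribution is determined by its restriction to the open orbit, and it is unique up to a scalar.

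Now suppose that $N'$ has a further root $\gamma$. Adding some of the $\beta_i$ to it, we may assume that $\pair{\gamma,\check\beta_i}\ge0$ for all $i$. We may also change the signs of the singleton coordinates by elements of $\mathrm O_{2n}$. Two cases remain.

If $\gamma=\varepsilon_j+\varepsilon_k$ with $j,k$ in different blocks, then invariance forces the support to miss the open orbit. If $\gamma=\pm(\varepsilon_{2i-1}-\varepsilon_{2i})$, its root group translates the ratio $t$ of the two proportional vectors in that block. On the open orbit the distribution has the form $|t|^{s}dt$ in this variable, with $s$ generic, and this is not translation invariant. In both cases the distribution vanishes.

So the datum is Eulerian, and Theorem \ref{main3} follows from Theorem \ref{main2}.\qed

\end{document}
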